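\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{The spectral gap of random Klein surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed non-orientable hyperbolic surfaces sampled from Norbury's measure on Gendulphe's regularised moduli space. For every value of the regularisation parameter, we prove that the first non-zero Laplace eigenvalue of the surface, and that of its orientation double cover, converge in probability to $\frac14$ as the genus grows. This value is optimal. The known proofs for orientable surfaces rest on all-order expansions of Mirzakhani's volume polynomials, whereas the volumes for Klein surfaces are not polynomials. We integrate by parts on the moduli space instead: on a surface with few short loops, the Weil--Petersson Laplacian pushes an eigenvalue $\lambda<\frac14$ upwards at the rate $\frac2\pi\lambda\sqrt{1-4\lambda}$. The argument needs only coarse volume estimates, which we obtain from a Mirzakhani-type recursion with positive kernels.
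\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article determines the spectral gap of a typical non-orientable hyperbolic surface of large genus. The proof has two halves. One estimates volumes of moduli spaces of bordered Klein surfaces, and the other follows the motion of small eigenvalues as the surface is deformed.

\subsection{Motivation and background}

Mirzakhani's recursion for Weil--Petersson volumes \cite{Mir07} made it possible to study random oriented hyperbolic surfaces. A central problem has been the size of their first non-zero Laplace eigenvalue $\lambda_1$, which is at most $\frac14+o(1)$ in large genus \cite{Che75}. Mirzakhani proved that $\lambda_1$ is typically bounded away from zero \cite{Mir13}. The bound was raised to $\frac3{16}-o(1)$ in \cite{WX22,LW24}, and to the optimal $\frac14-o(1)$ by Anantharaman and Monk \cite{AM25}. Hide, Macera and Thomas obtained a polynomial rate \cite{HMT25}, and He, Sun and Wu showed that most surfaces even have $\lambda_1>\frac14$ \cite{HSW26}. The last three works use the Selberg trace formula together with expansions of the volume polynomials to all orders in the inverse genus.

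For $g\in\frac12\mathbb Z$ with $g>1$, consider now closed non-orientable surfaces with $2g$ crosscaps. Their moduli space carries Norbury's measure $\nu$ \cite{Nor08}, whose total mass is infinite. Gendulphe \cite{Gen17} showed that the subset $\cM^{-,\epsilon}_g$, on which all one-sided geodesics have length at least $\epsilon$, has finite mass. Normalising gives a probability measure $\PP_g^\epsilon$.

Much less is known about this model. Stanford \cite{Sta23} found a recursion which gives the bordered volumes up to an error vanishing with $\epsilon$. Garcia-Failde, Gregori and Osuga \cite{GGO25} computed them exactly in Euler characteristic $-1$, where they involve logarithms and dilogarithms, and related them to refined topological recursion. They also explained the main difficulty in general topology: gluing two surfaces can create a short one-sided geodesic. We are not aware of any lower bound for $\lambda_1$ in this model. This leaves two questions.

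\begin{itemize}
\item[\textbf{Q1:}] Does a typical Klein surface of large genus have an optimal spectral gap?
\item[\textbf{Q2:}] Can this be decided without precise asymptotics for the volumes?
\end{itemize}
We answer both affirmatively.

\subsection{Main results and future directions}

Let $\widetilde X$ be the orientation double cover of $X$. Its spectrum contains that of $X$.

\begin{theorem}\label{thm:main}
For all $\epsilon>0$ and $\delta>0$ there is $c>0$ such that, for all sufficiently large $g\in\frac12\mathbb Z$,
\[
\PP^\epsilon_g\Big(\lambda_1(X)\geq\lambda_1(\widetilde X)\geq\tfrac14-\delta\Big)\geq1-g^{-c}.
\]
In particular, $\lambda_1(X)$ and $\lambda_1(\widetilde X)$ converge to $\frac14$ in probability.
\end{theorem}

The covers $\widetilde X$ are the real algebraic curves without real points. They form a locus of half the dimension of the moduli space of curves, so the theorems quoted above say nothing about them.

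The mechanism is a second variation formula. Suppose that $X$ looks like the hyperbolic plane near most of its points, and that an eigenvalue $\lambda<\frac14$ has an eigenfunction which is spread out. In a sense made precise in Theorem~\ref{thm:drift}, the Laplacian of $\lambda$ on the moduli space is then close to
\[
\frac2\pi\,\lambda\sqrt{1-4\lambda}>0 .
\]
A Laplacian has mean zero up to boundary terms, so such eigenvalues must be rare. To run this argument we need to know that short geodesics are few and far apart, and that $\lambda_1\geq g^{-o(1)}$. Both facts follow from volume ratios known up to constant factors, together with the exponential growth rate of the volumes.

Several ideas are borrowed. The integration by parts is modelled on the use of loop equations for extreme eigenvalues of random matrices and graphs \cite{HT05,HY24}. Our recursion modifies Stanford's and uses his crosscap integral. Inclusion--exclusion over short geodesics appears in \cite{LW24,AM25}. The surgery on iterated recursions is in the spirit of the bounded ratio lemma of \cite{BL21}, and our test functions are suggested by the one-eigenvalue instanton of \cite{SSS19}. The treatment of short loops follows \cite{MT22,GLST21}.

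\subsubsection{Future direction 1: the edge of the spectrum}
We do not obtain a polynomial rate for $\delta$, and we say nothing about fluctuations around $\frac14$. Our method would require a local spectral law for either.

\subsubsection{Future direction 2: the refinement parameter}
We treat Norbury's measure itself, which corresponds to $b=1$ in \cite{GGO25}. The questions raised there about general $b$ are not addressed.

\subsection*{Organisation}
Section~\ref{sec:geom} collects the geometric background. Section~\ref{sec:vol} proves the volume estimates, and Section~\ref{sec:typ} applies them to a typical surface. Section~\ref{sec:drift} contains the second variation formula, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}. One volume inequality is proved in Appendix~\ref{app}. Throughout, $c$ and $C$ are positive constants which may change from line to line and never depend on the topology.

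\section{Non-orientable hyperbolic geometry}\label{sec:geom}

\subsection{Regularised volumes}

In Fenchel--Nielsen coordinates, $\nu$ has a factor $d\ell\,d\theta$ for each two-sided curve and a factor $\coth(\ell/2)\,d\ell$ for each one-sided curve. We call a surface \emph{regularised} if it has no one-sided geodesic shorter than $\epsilon$, and we call minus its Euler characteristic its \emph{complexity}.

For $k,n\geq1$, let $V_{k,n}(L_1,\dots,L_n)$ be the volume of the moduli space of connected regularised surfaces, orientable or not, of complexity $k$ with $n$ labelled and oriented geodesic boundaries. Each surface is weighted by the inverse order of its automorphism group. The volume vanishes if $n>k+2$. Put
\[
W_{k,n}=L_1\cdots L_n\,V_{k,n},\qquad v_k=V_{k,1}(0),\qquad v_0=1.
\]
In this normalisation, \cite[Theorem 1.1]{GGO25} and the orientable volumes give $V_{1,3}=4$ and
\begin{equation}\label{eq:base}
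V_{1,2}=2\log\frac{\cosh\frac{L_1}2+\cosh\frac{L_2}2}{2\sinh^2\frac\epsilon2},\qquad
V_{1,1}=\frac{L_1^2+4\pi^2}{48}-\mathrm{Li}_2\Big(-\frac{\cosh^2\frac{L_1}4}{\sinh^2\frac\epsilon2}\Big).
\end{equation}

Mirzakhani's unfolding applies to $\nu$ as follows \cite{Nor08,Sta23}. A two-sided geodesic of length $x$, with one of the four choices of an orientation and a side, is cut into two labelled oriented boundaries and contributes the measure $x\,dx$. A one-sided geodesic of length $a/2$, with one of its two orientations, is cut into a boundary of length $a$ and contributes
\[
\sm(da)=\tfrac12\coth(a/4)\,da .
\]
Cutting preserves the regularisation but gluing need not. On regularised spaces, unfolding therefore gives upper bounds in general.

\subsection{McShane--Norbury identities}

For $L>0$ and $u,v\in\mathbb R$, define
\begin{gather*}
H(L,u)=\frac{\sinh\frac L2}{\cosh\frac L2+\cosh\frac u2}=\frac1{1+e^{(u-L)/2}}-\frac1{1+e^{(u+L)/2}},\qquad D(L,v)=\int_v^\infty H(L,u)\,du,\\
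R(L,a,x)=\tfrac12\big(D(L,x-a)+D(L,x+a)\big),\qquad T(L,a,x)=\tfrac12\int_{x-a}^{x+a}H(L,u)\,du .
\end{gather*}
Thus $D(L,0)=L$ and $R(L,a,x)=D(L,x+a)+T(L,a,x)$. On a surface of complexity at least $2$ whose first boundary has length $L$, the identities of \cite{Mir07,Nor08} read
\begin{equation}\label{eq:McS}
L=\sum_{j\geq2}\sum_\gamma R(L,L_j,\ell_\gamma)+\sum_{\{\gamma,\gamma'\}}D(L,\ell_\gamma+\ell_{\gamma'})+\sum_Q\big(R(L,a,x)+R(L,a',x)-L\big).
\end{equation}
The first two sums run over pairs of pants containing the first boundary, where $\gamma,\gamma'$ are interior two-sided geodesics. The last runs over two-bordered projective planes $Q$ containing the first boundary. Here $x$ is the length of the other boundary of $Q$, and $a/2$, $a'/2$ are the lengths of its two one-sided geodesics. The involution $a\mapsto a'$ preserves $\sm$. Stanford \cite[Section 3.2]{Sta23} evaluated the following integral, whose integrand is non-negative:
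\begin{equation}\label{eq:c}
\int_0^\infty\big(T(L,a,x)+T(L,a',x)-L\big)\,\sm(da)=\int_x^\infty uH(L,u)\,du\eqqcolon\mathsf c(L,x).
\end{equation}
Performing the integral in the middle gives his dilogarithmic expression.

\subsection{The Norbury form and the Weil--Petersson metric}\label{sec:WP}

Let $X=\Gamma\backslash\HH$ be closed and non-orientable. We write $w$ for its orientation line bundle, $\Delta\geq0$ for the Laplacian, and $\Delta_w$ for the Laplacian on sections of $w$. The spectrum of $\widetilde X$ is the union of those of $\Delta$ and $\Delta_w$. Set
\[
\sG=2(\Delta+2)^{-1},\qquad \xi(x)=\sum_{\gamma\in\Gamma\smallsetminus\{1\}}e^{-2d(x,\gamma x)} .
\]
The operator $\sG$ is symmetric, preserves positivity and fixes constants. Its kernel on $\HH$ is at least $ce^{-2d}$.

The Teichm\"uller space of $X$ is a totally geodesic submanifold of that of $\widetilde X$ for the Weil--Petersson metric. A tangent vector is a harmonic Beltrami differential, that is, a trace-free, symmetric, divergence-free field $M$ of endomorphisms of $TX$. We use the pointwise product $\langle M,M'\rangle=\frac12\tr MM'$, so that $M^2=|M|^2$, and the norm $\int_X|M|^2$. We need three classical facts.

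\begin{enumerate}
\item[(W1)] The path of conformal classes of the metrics $|(1+tM)\,\cdot\,|^2$ has zero acceleration at $t=0$ \cite{Ahl61}. Its hyperbolic area form is $\big(1-t^2(1-\sG)|M|^2+O(t^3)\big)dA$ \cite{Wol86}.
\item[(W2)] The orthogonal projection onto harmonic Beltrami differentials has kernel $\Pi_X(x,y)=\sum_{\gamma\in\Gamma}\Pi(x,\gamma y)\gamma_*$. Here $\Pi$ is the Bergman kernel of $\HH$, and $|\Pi|=\frac3{4\pi}\cosh^{-4}(d/2)$.
\item[(W3)] Every geodesic length satisfies $|d\log\ell(M)|\leq\|M\|_\infty$.
\end{enumerate}

\begin{proposition}\label{prop:torsion}
Up to a constant factor, $\nu=e^\varphi\,\mathrm{vol}_{\rm WP}$ for a smooth function $\varphi$. At every $X\in\cM_g^{-,\epsilon}$, the Beltrami differential $\nabla\varphi$ satisfies $|\nabla\varphi|\leq C\,\sG\xi$ pointwise, with $C=C(\epsilon)$.
\end{proposition}

\begin{proof}
Let $\mathcal E$ be the flat bundle with fibre $\mathfrak{sl}_2(\mathbb R)$. Its only cohomology is $H^1(X;\mathcal E)$, the tangent space to Teichm\"uller space. Stanford and Witten \cite[Section 3]{SW20} showed that $\nu$ is the Reidemeister torsion of $\mathcal E$.

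We have $\mathcal E=w\otimes(\mathbb R\oplus TX)$, with connection $(f,Y)\mapsto(df+Y^\flat,\nabla Y+f\,\mathrm{Id})$. The obvious metric on $\mathcal E$ induces a flat metric on $\det\mathcal E$, so Reidemeister and analytic torsion agree \cite[Theorem 0.2]{BZ92}. The $L^2$ metric on harmonic $\mathcal E$-valued one-forms is a constant multiple of the Weil--Petersson metric \cite{Gol84}. Hence $e^\varphi=(\det\Delta_0^{\mathcal E}/\det\Delta_2^{\mathcal E})^{\pm1/2}$, where the sign will play no role.

Integration by parts gives $\Delta_0^{\mathcal E}=(\Delta_w+2)\oplus(\nabla^*\nabla+1)$. The Hodge star identifies $\Delta_2^{\mathcal E}$ with $\Delta_0^{\mathcal E\otimes w}$. Rotation through a right angle identifies $TX$ with $w\otimes TX$, so the second summands cancel:
\[
\varphi=\pm\tfrac12\big(\log\det(\Delta_w+2)-\log\det(\Delta+2)\big).
\]
The resolvent kernels of these two operators differ by a sum over the orientation-reversing elements of $\Gamma$, each of which moves every point by at least $\epsilon$. The kernel of $(\Delta+2)^{-1}$ on $\HH$ and its first two derivatives are $O(e^{-2d})$ for $d\geq\epsilon$. The first variation of $\Delta$ is $2\tr(M\,\mathrm{Hess})$. Therefore $d\varphi(M)=\int\langle M,M_0\rangle$ with $|M_0|\leq C\xi$, and $\nabla\varphi=\Pi_XM_0$. Now use (W2).
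\end{proof}

\section{Volumes in large genus}\label{sec:vol}

Throughout this section $\epsilon\leq\frac15$.

\subsection{A positive recursion}

The crosscap kernel adapted to the regularisation is
\[
K(L,x)=\tfrac12\mathsf c(L,x)+\int_{2\epsilon}^\infty D(L,x+a)\,\sm(da)-\int_0^{2\epsilon}T(L,a,x)\,\sm(da).
\]

\begin{proposition}\label{prop:rec}
Let $k\geq2$ and $B=(L_2,\dots,L_n)$. Then
\begin{align*}
W_{k,n}(L,B)={}&\frac12\iint D(L,x+y)\Big(W_{k-1,n+1}(x,y,B)+\sum W_{k_1,n_1}(x,B_1)\,W_{k_2,n_2}(y,B_2)\Big)dx\,dy\\
&+\int K(L,x)\,W_{k-1,n}(x,B)\,dx+\sum_{j=2}^n2L_j\int R(L,L_j,x)\,W_{k-1,n-1}(x,B\smallsetminus L_j)\,dx ,
\end{align*}
where $x,y>0$, and the inner sum is over $B_1\sqcup B_2=B$ and $k_1+k_2=k-1$ with $k_1,k_2\geq1$. Each $V_{k,n}$ has polynomial growth.
\end{proposition}

\begin{proof}
Let $X$ be any surface of this type, regularised or not, and let $\mathcal A$ be its set of simple one-sided geodesics shorter than $\epsilon$. They are disjoint by the collar lemma. Cutting along a subset $\mathcal B\subset\mathcal A$ leaves a connected surface of complexity $k$. Apply \eqref{eq:McS} to it, multiply by $(-1)^{|\mathcal B|}$ and sum over $\mathcal B$. The left-hand side becomes $L\,\one_{\mathcal A=\varnothing}$.

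On the right, a pair of pants with a boundary coming from $\alpha\in\mathcal B$ closes up in $X$ to a projective plane $Q\supset\alpha$. We group its term with that of $Q$. For each pair of pants or projective plane $P\subset X$, the sum over the part of $\mathcal B$ outside $P$ gives the indicator that $X\smallsetminus P$ is regularised. The pairs of pants keep their weights, and the weight of $Q$ becomes
\[
R(L,a,x)\one_{a\geq2\epsilon}+R(L,a',x)\one_{a'\geq2\epsilon}-L=\big(T(L,a,x)+T(L,a',x)-L\big)+r(a)+r(a'),
\]
where $r(a)=D(L,x+a)\one_{a\geq2\epsilon}-T(L,a,x)\one_{a<2\epsilon}$. By \eqref{eq:c}, this weight is $\sm$-integrable with integral $2K(L,x)$.

No condition is left on the geodesics which cross $\partial P$, so we may unfold over the whole moduli space. Each glued curve has a preferred side and contributes $\frac12x\,dx$. A pair of pants has volume $4$, the pair $\{\gamma,\gamma'\}$ is unordered, and $Q$ is integrated against $\sm(da)$. This gives the formula. Absolute convergence and polynomial growth follow by induction from \eqref{eq:base}.
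\end{proof}

\begin{lemma}\label{lem:ker}
Let $d(t)=2\log(1+e^{-t/2})$.
\begin{enumerate}
\item[(a)] $\frac12xD(L,x)+H(L,x)\leq K(L,x)\leq C\,\mathsf c(L,x)$.
\item[(b)] $|\partial_{L_i}\log V_{k,n}|\leq2$.
\item[(c)] $D(L,L+t)\leq d(t)$ for all $t$. If $L+t\geq0$, then $D(L,L+t)\geq(1-2e^{-L/2})d(t)$ and $\mathsf c(L,L+t)\leq C(1+L+|t|)d(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\partial_u\log H|\leq\frac12$. Hence $\mathsf c=xD+\int_x^\infty D\geq xD+4H$ and $T(L,a,x)\leq ae^{a/2}H(L,x)$. Since $\int_0^{2/5}ae^{a/2}\sm(da)<1$, the negative part of $K$ is at most $H(L,x)$. This gives the lower bound in (a). The upper bound holds because $\sm(da)\leq C\,da$ for $a\geq2\epsilon$.

Next, $|\partial_L\log(H/L)|\leq\frac12$. The kernels $D$ and $R$ are positive superpositions of the functions $H(L,u)$, and $K$ is a signed superposition of total variation at most $3K$. So (b) follows from the recursion and \eqref{eq:base}. Part (c) follows from the second formula for $H$.
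\end{proof}

\begin{proposition}\label{prop:dil}
There is $\epsilon_0\in(0,\frac15]$ such that $V_{k+1,n+1}(0)\leq Ck\,V_{k,n}(0)$ whenever $\epsilon\leq\epsilon_0$ and $k,n\geq1$.
\end{proposition}

The proof is in Appendix~\ref{app}. From now until Section~\ref{sec:alleps}, we fix $\epsilon\leq\epsilon_0$.

It is convenient to make the recursion linear. For a list $\mathbf L$ of $n$ lengths with sum $S$, let $U_k(\mathbf L)$ be the sum of the products $\prod_iW_{k_i,n_i}(\mathbf L_i)$ over all partitions of $\mathbf L$ into non-empty blocks $\mathbf L_i$ and all $k_i\geq1$ with sum $k$. In particular, $U_0$ is the indicator of the empty list and $U_k(1)=W_{k,1}(1)\asymp v_k$. Then $U_{k+1}=\cK U_k$, where $\cK f(\varnothing)=0$ and
\begin{align*}
\cK f(L,B)={}&\frac12\iint D(L,x+y)f(x,y,B)\,dx\,dy+\int K(L,x)f(x,B)\,dx\\
&+\sum_j2L_j\int R(L,L_j,x)f(x,B\smallsetminus L_j)\,dx+\sum_{J\subset B,\ |J|\leq2}W_{1,|J|+1}(L,J)\,f(B\smallsetminus J).
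\end{align*}
Any entry of the list may play the role of $L$, and \emph{we always choose a shortest one}. We call the four terms \emph{splitting}, \emph{crosscap}, \emph{merging} and \emph{closing} moves. All have positive weights, and $U_k(1)$ is the total weight of the sequences of $k$ moves which lead from the list $(1)$ to the empty list.

\subsection{The exponential growth rate}

\begin{proposition}\label{prop:growth}
As $k\to\infty$, we have $v_k=k!\,(8\pi^2+o(1))^k$.
\end{proposition}

\begin{proof}
Define $A$ by $A(0)=0$ and $A'(z)=z\sin(2\pi z)/2\pi$, so that $A(\frac12)=1/8\pi^2$. For $0<z<\frac12$, Euler's beta integral gives
\begin{equation}\label{eq:beta}
I(z)\coloneqq2\int_0^\infty H(L,u)\cosh zu\,du=\frac{2z\sinh zL}{A'(z)},\qquad\int_{\mathbb R}d(t)e^{zt}dt=\frac1{A'(z)} .
\end{equation}

\emph{Upper bound.} Fix $z^*<\frac12$ and $\eta>0$, and let $0<z\leq z^*$. We apply $\cK$ to $\Psi_z=\prod_i2\sinh zL_i$. Write $P=\Psi_z(B)$, so that $IP=z\Psi_z/A'$, and put
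\[
\mathsf S=\frac{I'P}{2z}=\frac Pz\int_0^\infty H(L,u)\,u\sinh zu\,du,\qquad \mathsf M=\frac{I\,\partial_zP}z .
\]
Write each kernel as an integral of $H(L,u)$ over $u>0$, and integrate first in the other variables.
\begin{itemize}
\item Since $\frac12\iint_{x+y\leq u}4\sinh zx\sinh zy\leq u\sinh(zu)/z$, splitting contributes at most $\mathsf S$.
\item Since $\frac u2\int_0^u2\sinh zx\,dx\leq u\sinh(zu)/z$, the term $\frac12\mathsf c$ of $K$ contributes at most $\mathsf S$. The second term of $K$ contributes at most $CIP/z^2$.
\item Since $\big(\int_0^{u+L_j}+\int_0^{|u-L_j|}\big)2\sinh zx\,dx\leq4\cosh(zu)\cosh(zL_j)/z$, merging contributes at most $\mathsf M$.
\item By \eqref{eq:base}, $W_{1,n}\leq Cz^{-3}\Psi_z$. Since $A'\leq z^2$, each closing move contributes at most $CIP/z^2$.
\end{itemize}
We have $I'/I\leq C(z^*)\,L\coth zL$, and $L\coth zL$ increases with $L$. As $L$ is a shortest entry, $(n-1)\mathsf S\leq C(z^*)\mathsf M$.

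To control the number of closing moves, set $\omega_0=1$ and $\omega_{n+1}=\kappa_n\omega_n$, where $\kappa_n=1$ for $n<n_0$ and $\kappa_n=n^{2/3}$ otherwise. For large $n_0$ we have $(\kappa_n-1)\mathsf S\leq\eta\mathsf M$. Also $n^i\omega_{n-i-1}\leq C(n_0)\,\omega_n$ for $i\leq2$. Since $2\mathsf S+\mathsf M=\partial_z(IP)/z$, there is an integer $p=p(z^*,\eta)\geq1$ such that
\[
\cK\big(z^{p+1}\omega\Psi_z\big)\leq(1+\eta)\,\omega\,\partial_z\big(z^{p+1}\Psi_z/A'(z)\big).
\]
We claim that for all $k$ and all $z\leq z^*$,
\[
\frac{p!\,A'(z)A(z)^{k+p}}{(1+\eta)^k(k+p)!}\,U_k\leq z^{p+1}\omega\Psi_z .
\]
This is clear for $k=0$. To pass from $k$ to $k+1$, apply $\cK$ and integrate from $0$ to $z$. Evaluating at the list $(1)$, and letting $\eta\to0$ and $z^*\to\frac12$, gives the upper bound.

\emph{Lower bound.} Fix $0<z_*<z^*<\frac12$. Put $r=\lceil k^{1/3}\rceil$, $m=k-2r$ and $a=A(z^*)-A(z_*)$. For $0\leq i\leq m$, define $z_i$ and $\bar S_i$ by
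\[
A(z_i)=A(z^*)-ai/m,\qquad\bar S_i=mA'(z_i)/a .
\]
We keep only the following sequences of moves.

The first move is a crosscap move with output $S_0\in[\bar S_0,\bar S_0+1]$. Its weight is at least $ce^{-\bar S_0/2}$. The last $2r-1$ moves are merging and crosscap moves with outputs in $[1,2]$, followed by one closing move. From any list of at most $r$ entries, all at least $1$, they have total weight at least $c^r$.

The $m$ moves in between are not closing moves. They keep at most $r$ entries, all at least $r$, and change the sum from $S_i$ to $S_{i+1}=S_i+t_i$ with $|t_i|\leq r$. Given $t_i$, the weights of the allowed merging, crosscap and splitting moves are at least $D(L,L+t_i)$ times
\[
S_i-L,\qquad\tfrac12(L-2r),\qquad\tfrac12(L-3r),
\]
respectively. The exception is that splitting is forbidden when there are already $r$ entries, and then $L\leq S_i/r$. By Lemma~\ref{lem:ker}(c), the total is at least $(1-o(1))S_i\,d(t_i)$ as long as $S_i\geq ck$.

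It remains to bound $\int\prod_iS_i\,d(t_i)\,dt_i$ from below. Give the $t_i$ independent laws with densities $A'(z_i)e^{z_it}d(t)$, which is possible by \eqref{eq:beta}. They have uniform exponential tails, and their means are $-A''(z_i)/A'(z_i)=\bar S_{i+1}-\bar S_i+O(1/k)$. With probability tending to one, all $|t_i|\leq r$ and $S_i=(1+o(1))\bar S_i$ uniformly in $i$. On this event, summation by parts and $z_i-z_{i+1}=(1+o(1))/\bar S_i$ give $\sum z_it_i\leq m+\bar S_m/2+o(k)$. Therefore
\[
\prod_{i<m}\frac{S_i\,e^{-z_it_i}}{A'(z_i)}\geq\Big(\frac m{ea}\Big)^me^{-\bar S_m/2-o(k)},
\]
and so $U_k(1)\geq k!\,a^{-k}\exp\big(-(\bar S_0+\bar S_m)/2-o(k)\big)$. Finally let $z_*\to0$ and $z^*\to\frac12$, noting that $A'$ vanishes at both ends.
\end{proof}

\subsection{Adding a crosscap}

\begin{proposition}\label{prop:ratio}
For all $k\geq1$, we have $v_{k+1}\geq ck\,v_k$.
\end{proposition}

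\begin{proof}
Keep only the crosscap term with $x\in[L-1,L]$ in Proposition~\ref{prop:rec}. By Lemma~\ref{lem:ker}, $W_{j+1,n}(L,B)\geq cL\,W_{j,n}(L,B)$ for $L\geq2$. Hence $U_{j+1}\geq c\ell\,U_j$ on every list with an entry larger than $\ell\geq2$.

Let $\ell=k/q^4$, where $q$ is a large constant. Iterate the recursion from the list $(1)$, and stop as soon as an entry exceeds $\ell$. The same stopped sequences occur in the expansions of $U_k(1)$ and $U_{k+1}(1)$. Consequently
\[
U_{k+1}(1)\geq c\ell\,\big(U_k(1)-E_k\big),
\]
where $E_k$ is the weight of the sequences in $U_k(1)$ which are never stopped.

To bound $E_k$, use the test functions $f_z=q^n\sqrt{n!}\,e^{zS}$ with $\frac18\leq z\leq\frac14$. By Lemma~\ref{lem:ker}(c) and \eqref{eq:base}, the four moves give
\[
\cK f_z\leq C\big(q\sqrt n\,(1+L)+(1+L)+S/q+\sqrt n\big)f_z .
\]
Along an unstopped sequence, $n\leq k+1$ and $L\leq\min(\ell,S/n)$, so $q\sqrt n\,L\leq\sqrt{kS}/q$. For large $k$ we obtain
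\[
\cK f_z\leq C\,\frac{k+S}q\,f_z\leq\frac{Ck}q\,f_{z+1/(8k)},
\]
with $C$ independent of $q$. Starting from $U_0\leq f_{1/8}$ gives $E_k\leq2q(Ck/q)^k$. For large $q$, Proposition~\ref{prop:growth} shows that $E_k\leq\frac12U_k(1)$ once $k$ is large. The remaining values of $k$ are absorbed in $c$.
\end{proof}

\begin{corollary}\label{cor:vol}
For $0\leq j\leq k$ and every list $\mathbf L$ of $n\geq1$ lengths with sum $S$,
\[
v_jv_{k-j}\leq Ce^{-c\min(j,k-j)}v_k,\qquad U_k(\mathbf L)\leq(Cn)^ne^{2S}v_k\prod_iL_i .
\]
Moreover, $\nu(\cM^{-,\epsilon}_g)\geq c\,v_k$ for $k=2g-2$.
\end{corollary}

\begin{proof}
Let $1\leq j\leq k/2$. Propositions~\ref{prop:growth} and~\ref{prop:ratio} give $v_jv_{k-j}\leq(Cj/k)^jv_k$, which suffices when $j\leq k/(eC)$. For larger $j$, Proposition~\ref{prop:growth} gives $v_jv_{k-j}=e^{o(k)}\binom kj^{-1}v_k$.

Next, apply Proposition~\ref{prop:dil} until one boundary is left or the complexity is one, and then Proposition~\ref{prop:ratio}. This gives $V_{k,n}(0)\leq C^nv_k$. The bound on $U_k$ follows from Lemma~\ref{lem:ker}(b) and the first inequality, since there are at most $n^n$ partitions.

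Finally, let $N$ count the simple one-sided geodesics of length in $[\epsilon,2\epsilon]$ on a closed regularised surface. By the collar lemma, such geodesics cross neither each other nor shorter ones, so unfolding is exact. It gives $\int N\,d\nu\geq cv_k$ and $\int N^2d\nu\leq Cv_k$. The Cauchy--Schwarz inequality yields $\nu(N\geq1)\geq cv_k$.
\end{proof}

\section{The geometry of a typical Klein surface}\label{sec:typ}

From now on $X$ is closed and $k=2g-2$, so that $X$ has area $2\pi k$. Let $\sys$ and $\sys^-$ be the lengths of its shortest geodesic and of its shortest one-sided geodesic. Let $N_R$ count its simple closed geodesics of length at most $R$. Unfolding and Corollary~\ref{cor:vol} give, for $r\leq\epsilon$,
\begin{equation}\label{eq:short}
\EE N_R\leq C(R),\qquad\PP(\sys<r)\leq Cr^2,\qquad\PP(\sys^-<\epsilon+r)\leq Cr .
\end{equation}
A \emph{piece} of $X$ is a connected surface with geodesic boundary obtained as a component after cutting $X$ along disjoint simple closed geodesics. Let $\tau(X)$ be the least total boundary length of a piece which is a pair of pants.

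\begin{proposition}\label{prop:typ}
Fix $0<\theta<\frac1{100}$. With probability at least $1-Ck^{-\theta}$,
\begin{equation}\label{eq:good}
\sys\geq k^{-\theta},\qquad\sys^-\geq\epsilon+k^{-\theta},\qquad\tau\geq\tfrac1{10}\log k,\qquad\lambda_1(\widetilde X)\geq k^{-5\theta}.
\end{equation}
\end{proposition}

\begin{proof}
The first two conditions follow from \eqref{eq:short}. Consider pieces of complexity $j$ with $n$ boundaries of total length at most $\ell$, where $\ell\geq1$. Each boundary is glued to itself, to another boundary of the piece, or to the complement. By Corollary~\ref{cor:vol}, the expected number of such pieces is at most
\begin{equation}\label{eq:piece}
(2n\ell)^{Cn}e^{4\ell}\,v_jv_{k-j}/v_k .
\end{equation}
For orientable pieces we gain a factor $(2/3)^j$. Indeed, Weil--Petersson volumes of complexity $j$ are at most $Ce^{\ell/2}j!\,(4\pi^2)^j$ (see \cite{Mir13,MZ15} and \cite[(2.20), (2.22)]{HSW26}), and we compare this with Proposition~\ref{prop:growth}. For $j=1$, $n=3$ and $\ell=\frac1{10}\log k$, Proposition~\ref{prop:ratio} shows that \eqref{eq:piece} is $O(k^{-1/2})$. This proves the third condition.

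Suppose now that $\sys\geq k^{-\theta}$ and $\lambda_1(\widetilde X)<k^{-5\theta}$. Choose a first eigenfunction which is even or odd under the deck involution. Cheeger's argument gives a connected smooth domain $Y\subset X$, coming from a positive superlevel set, with $|\partial Y|\leq2k^{-5\theta/2}|Y|$. In the even case we can arrange that $|Y|\leq\pi k$. In the odd case the superlevel set is disjoint from its image under the involution, so $Y$ is orientable.

Fill in the complementary discs of $Y$ and straighten its boundary. We claim that this yields a piece whose complexity $j$ satisfies
\[
\big|2\pi j-|Y|\big|\leq|\partial Y| .
\]
A disc has area at most its perimeter. An essential subsurface lifts to the cover defined by its fundamental group. The part of the lift outside the convex core has area at most the perimeter, because the field $\tanh(r)\partial_r$ has divergence one in a funnel. Applying this to the filled domain and to the components of its complement proves the claim.

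For large $k$, the piece has boundary length at most $jk^{-2\theta}$. It therefore has $1\leq n\leq jk^{-\theta}$ boundaries, and in particular $j\geq k^\theta$. Either $j\leq\frac23k$ or the piece is orientable. In both cases \eqref{eq:piece}, with the extra factor in the orientable case, is at most $e^{-cj+o(j)}$ by Corollary~\ref{cor:vol}. Summing over $n$ and $j\geq k^\theta$ completes the proof.
\end{proof}

The following is the non-orientable form of an observation of Monk and Thomas \cite{MT22}.

\begin{lemma}\label{lem:cyclic}
If $\tau(X)>8R$, then for every $x\in\HH$ the elements $\gamma\in\Gamma$ with $d(x,\gamma x)\leq R$ generate a cyclic group.
\end{lemma}

\begin{proof}
Call $\gamma$ minimal if the closed disc with diameter $[x,\gamma x]$ contains no other point of $\Gamma x$. By induction on the displacement, the group in question is generated by minimal elements of displacement at most $R$. Diameters of such discs cannot cross, so the corresponding loops are simple and meet only at the base point.

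If the group is not cyclic, two of these loops do not commute. A regular neighbourhood of their union is then an essential subsurface of complexity one, with boundary length at most $4R$ after straightening. Cutting it along at most two curves homotopic to the loops gives a pair of pants with boundary length at most $8R$.
\end{proof}

\section{The motion of small eigenvalues}\label{sec:drift}

This section is deterministic. We write $\lambda=s(1-s)$ with $\frac12<s\leq1$, and $G_\lambda$ for the kernel of $(\Delta-\lambda)^{-1}$ on $\HH$.

\subsection{A computation in the hyperbolic plane}

\begin{lemma}\label{lem:plane}
Let $\Delta f=\lambda f$ on $\HH$, and suppose that the trace-free Hessian $h$ of $f$ is $O(e^{s\,d(o,\cdot)})$. Let $G$ be $G_\lambda$ or a smooth compactly supported radial kernel. Then
\[
\int_\HH G(x,x')\,\Pi(x,x')h(x')\,dx'=\kappa(G,\lambda)\,h(x)
\]
for a real number $\kappa(G,\lambda)$ independent of $f$ and $x$. Moreover $\kappa(G_\lambda,\lambda)=\dfrac1{2\pi(s+1)}$.
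\end{lemma}

\begin{proof}
The integral converges absolutely. Only the angular Fourier modes $\pm2$ of $f$ around $x$ contribute. Each is the regular solution of a radial equation, and is determined by $h(x)$. The resulting linear map commutes with $O(2)$, so it is a real scalar.

To compute it, take $f=y^s$ in the upper half-plane. As a Beltrami differential, $h=-\frac12s(s+1)y^s$. The Bergman kernel is
\[
\Pi(i,z)=\frac2\pi\,y^2\int_0^\infty\zeta^3e^{-\zeta}e^{i\zeta z}\,d\zeta,\qquad y=\operatorname{Im}z .
\]
Using $\Delta(y^ae^{i\zeta z})=\big(a(1-a)y^a+2a\zeta y^{a+1}\big)e^{i\zeta z}$, we find that
\[
u=\frac{(y+1/\zeta)\,y^se^{i\zeta z}}{2(s+1)\zeta}\qquad\text{solves}\qquad(\Delta-\lambda)u=y^{s+2}e^{i\zeta z}.
\]
Both $u$ and $G_\lambda(y^{s+2}e^{i\zeta z})$ are $O(y^{1/2})$, since $G_\lambda y^{1/2}=y^{1/2}/(\frac14-\lambda)$. Both have frequency $\zeta$ in $\operatorname{Re}z$. No non-zero $\lambda$-eigenfunction has these two properties, so the two functions agree. The bound $y^{s+2}e^{-\zeta y}\leq C\zeta^{-s-3/2}y^{1/2}$ justifies exchanging the integrals, and
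\[
\kappa(G_\lambda,\lambda)=\frac2\pi\int_0^\infty\zeta^3e^{-2\zeta}\,\frac{1+1/\zeta}{2(s+1)\zeta}\,d\zeta=\frac1{2\pi(s+1)}.\qedhere
\]
\end{proof}

\subsection{The drift inequality}

In what follows, $\Delta$ stands for either the untwisted or the twisted Laplacian of $X$. Let $f_i$ be a real orthonormal eigenbasis, with eigenvalues $\lambda_i$ and trace-free Hessians $h_i$. Bochner's formula gives $\|h_i\|^2=\frac14\lambda_i(\lambda_i+2)$. Put
\[
e_i=\lambda_if_i^2+|\nabla f_i|^2+|h_i|^2,\qquad\Lambda(E)=\sum_{\lambda_i\leq E}\lambda_i,\qquad\varrho(E)=\sup_X\sum_{\lambda_i\leq E}e_i .
\]
Thus $\int e_i\leq3\lambda_i$ when $\lambda_i\leq\frac14$. Let $\mathscr L=\operatorname{div}_\nu\nabla$, where $\nabla$ is the Weil--Petersson gradient.

\begin{theorem}\label{thm:drift}
Let $0<E<E'<\frac14$. There are constants $c,C,\beta>0$, independent of $g$, and a smooth function $\Theta$ on the moduli space such that, at every $X\in\cM_g^{-,\epsilon}$,
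\[
\mathscr L\Theta\leq-c\,\Lambda(E)+C\varrho(E')\Big(\Lambda(E')+\int_X(\xi-\beta)_+\Big),\qquad\|\nabla\Theta\|_\infty\leq C\varrho(E').
\]
\end{theorem}

\begin{proof}
Choose $E<E_1<E_2<E'$. Take a smooth function $F$ with $-1\leq F'\leq0$, with $F'=-1$ on $[0,E]$ and with $F=0$ on $[E_1,\infty)$. Set $\Theta=\tr F(\Delta)$. Take also a smooth function $\psi$ which is $0$ on $[0,E_2]$ and $1$ on $[E',\infty)$.

\emph{Step 1: the variation of $\Theta$.} Along the path in (W1), the Dirichlet form is
\[
\int_X\Big(|\nabla f|^2-2t\langle M\nabla f,\nabla f\rangle+2t^2|M|^2|\nabla f|^2\Big)+O(t^3).
\]
Hence the Laplacian is $\Delta+t\Delta^M+t^2\Delta^{MM}+O(t^3)$. As $M$ is divergence-free,
\[
\Delta^Mf_i=4\langle M,h_i\rangle,\qquad\Delta^{MM}_{ii}=2\int|M|^2|\nabla f_i|^2+\lambda_i\int f_i^2\,(1-\sG)|M|^2 .
\]
Here subscripts denote matrix entries in the basis $(f_i)$. Perturbation theory gives
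\begin{align}
d\Theta(M)&=-2\sum_iF'(\lambda_i)\int\langle M\nabla f_i,\nabla f_i\rangle,\label{eq:first}\\
\tfrac12\partial_t^2\Theta&=\sum_iF'(\lambda_i)\Delta^{MM}_{ii}+\frac12\sum_{i,j}\frac{F'(\lambda_i)-F'(\lambda_j)}{\lambda_i-\lambda_j}\,(\Delta^M_{ij})^2,\label{eq:second}
\end{align}
where the quotient means $F''(\lambda_i)$ if $\lambda_i=\lambda_j$. By (W2), $\Pi_X$ is uniformly bounded on $L^\infty$, so \eqref{eq:first} gives the bound on $\nabla\Theta$.

By (W1) and Proposition~\ref{prop:torsion}, $\mathscr L\Theta$ is the sum of $\partial_t^2\Theta$ over an orthonormal basis $(M_a)$, plus $d\Theta(\nabla\varphi)$. The latter term is $\sum_iF'(\lambda_i)\,O\big(\int e_i\,\sG\xi\big)$. The function $b=\sum_a|M_a|^2$ is the real trace of $\Pi_X(x,x)$, so $b=\frac3{2\pi}+O(\xi)$. As $1-\sG$ kills constants,
\begin{equation}\label{eq:diag}
\sum_a\Delta^{M_aM_a}_{ii}=\frac3\pi\lambda_i+O\Big(\int(\xi+\sG\xi)\,e_i\Big).
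\end{equation}

\emph{Step 2: interactions between small eigenvalues.} For $\lambda\leq E_1$, put $\psi_\lambda(t)=\psi(t)/(t-\lambda)$ and
\[
\Sigma_i=\sum_a\big\langle\Delta^{M_a}f_i,\ \psi_{\lambda_i}(\Delta)\,\Delta^{M_a}f_i\big\rangle .
\]
Summed over $a$, the last term of \eqref{eq:second} is $-\sum_iF'(\lambda_i)\Sigma_i$, plus a sum over $\lambda_i,\lambda_j\leq E'$ of $\sum_a(\Delta^{M_a}_{ij})^2$ with bounded coefficients. Bessel's inequality gives
\[
\sum_a(\Delta^{M_a}_{ij})^2\leq4\int|\nabla f_i|^2|\nabla f_j|^2 ,
\]
so this remainder is $O\big(\varrho(E')\Lambda(E')\big)$.

\emph{Step 3: interaction with the rest of the spectrum.} Fix $\eta>0$. The Selberg transforms of real, smooth, compactly supported radial kernels form an algebra of rapidly decreasing functions on $[0,\infty)$. It separates points and has no common zero, so it is dense in $C_0[0,\infty)$. Its product with $(1+t)^{2/3}$ is dense too, since the closure of that product is an ideal with no common zero. By compactness there are finitely many such kernels with the following property: for each $\lambda\in[0,E_1]$, one of them, $G$, has a transform $\widehat G$ with
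\[
|\widehat G(t)-\psi_\lambda(t)|\leq\eta\,(1+t)^{-2/3}\qquad(t\geq0).
\]

Take $\lambda=\lambda_i$. Replacing $\psi_{\lambda_i}$ by $\widehat G$ changes $\Sigma_i$ by at most $16\eta\int b|h_i|^2$, and gives
\[
16\int_X\int_\HH G(x,y)\,\big\langle h_i(x),\Pi_X(x,y)h_i(y)\big\rangle\,dy\,dx .
\]
On the support of $G$ we have $|\Pi_X-\Pi|(x,y)\leq C(\eta)\min(\xi(x),\xi(y))$. Replacing $\Pi_X$ by $\Pi$ therefore costs at most $C(\eta)\int\xi|h_i|^2$, and by Lemma~\ref{lem:plane} it leaves $16\,\kappa(G,\lambda_i)\|h_i\|^2$.

Since $\psi=1$ on the spectrum of $\HH$, Plancherel's formula gives $\|G-G_{\lambda_i}\|_{L^2(\HH)}\leq C\eta$. Apply Lemma~\ref{lem:plane} at a point where $|h_i|$ is maximal, and use the Cauchy--Schwarz inequality. This gives $|\kappa(G,\lambda_i)-\kappa(G_{\lambda_i},\lambda_i)|\leq C\eta$, unless $h_i=0$, in which case $\Sigma_i=\lambda_i=0$. As $\lambda_i+2=(1+s_i)(2-s_i)$, we conclude that
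\begin{equation}\label{eq:Sigma}
\Big|\Sigma_i-\frac2\pi\lambda_i(2-s_i)\Big|\leq C\eta\lambda_i+C(\eta)\int\xi\,e_i .
\end{equation}

\emph{Step 4: conclusion.} We have $3-2(2-s_i)=\sqrt{1-4\lambda_i}$. Steps 1 and 2, together with \eqref{eq:diag} and \eqref{eq:Sigma}, give
\[
\mathscr L\Theta=\sum_iF'(\lambda_i)\Big(\frac2\pi\lambda_i\sqrt{1-4\lambda_i}+r_i\Big)+O\big(\varrho(E')\Lambda(E')\big),\qquad
|r_i|\leq C\eta\lambda_i+C(\eta)\int(\xi+\sG\xi)\,e_i .
\]
Now bound $\xi$ by $\beta+(\xi-\beta)_+$. Choose $\eta$, and then $\beta$, so small that the parts of $r_i$ proportional to $\lambda_i$ are at most half of the main term. Since $\sG$ preserves integrals, the remaining parts sum to at most $C\varrho(E')\int(\xi-\beta)_+$.
\end{proof}

\section{The spectral gap}\label{sec:proof}

\subsection{Small values of the regularisation parameter}

We may assume that $\delta<\frac14$. Put $\theta=\delta/64000$.

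\begin{lemma}\label{lem:deloc}
Suppose that $\sys(X)\geq\frac12k^{-\theta}$ and $\tau(X)\geq\frac1{20}\log k$. Then
\[
\varrho\big(\tfrac14-\tfrac\delta2\big)\leq Ck^{-17\theta},\qquad\Lambda\big(\tfrac14-\tfrac\delta2\big)\leq Ck .
\]
Moreover, for each $\beta>0$ there are $R_0$ and $C$ such that $\int_X(\xi-\beta)_+\leq Ck^{2\theta}N_{R_0}$.
\end{lemma}

\begin{proof}
Distinct points of an orbit $\Gamma x$ are at least $\sys(X)$ apart. So at most $Ck^{2\theta}e^r$ of them lie within distance $r$ of $x$, and $\xi\leq Ck^{2\theta}$. Let $R=\frac1{200}\log k$ and $t=R/8$. By Lemma~\ref{lem:cyclic}, at most $CRk^\theta$ orbit points lie within distance $R$.

For $t\geq1$, the heat kernel of $\HH$ at distance $r$ is at most $Ce^{-t/4-r^2/4t}$ \cite{DM88}. Also $r^2/4t\geq2r$ for $r\geq R$. Summing over the orbit, in both the twisted and the untwisted case, we get
\[
\sum_{\lambda_i\leq1/4-\delta/2}f_i(x)^2\leq e^{(1/4-\delta/2)t}\cdot CRk^{2\theta}e^{-t/4}\leq Ck^{-17\theta}.
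\]
Integration over $X$ bounds the number of these eigenvalues, and hence $\Lambda$. Elliptic estimates in $\HH$ give $e_i(x)\leq C\int_{B(x,1)}f_i^2$, which bounds $\varrho$.

If all loops at $x$ are longer than $R_0$, then $\xi(x)\leq Ce^{-R_0}\leq\beta$ for large $R_0$. Otherwise the shortest loop at $x$ is simple, so it is homotopic to a simple closed geodesic of length at most $R_0$ or to the double of one. For each such geodesic, the corresponding points $x$ fill an area at most $C(R_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\epsilon\leq\epsilon_0$]
Let $\chi$ be a product of three Lipschitz cut-off functions, of $\log\sys$, $\log\sys^-$ and $\log\tau$. Choose it to be $1$ when the first three conditions in \eqref{eq:good} hold, and to vanish unless
\[
\sys\geq\tfrac12k^{-\theta},\qquad\sys^-\geq\epsilon,\qquad\tau\geq\tfrac1{20}\log k .
\]
By (W3) we can arrange that $|d\chi(M)|\leq Ck^\theta\|M\|_\infty$. By Mumford's criterion, $\chi$ has compact support. Therefore
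\[
\EE[\chi\,\mathscr L\Theta]=-\EE[d\chi(\nabla\Theta)] .
\]
Fix one of the two Laplacians, and let $0<E<E'\leq\frac14-\frac\delta2$. Insert Theorem~\ref{thm:drift}, Lemma~\ref{lem:deloc} and \eqref{eq:short} into this identity. We obtain
\[
\EE[\chi\Lambda(E)]\leq Ck^{-17\theta}\big(\EE[\chi\Lambda(E')]+k^{2\theta}+k^\theta\big)\leq Ck^{-15\theta}\big(\EE[\chi\Lambda(E')]+1\big).
\]
Start from the bound $Ck$ at $\frac14-\frac\delta2$, and apply this inequality $\lceil1/\theta\rceil$ times along a fixed decreasing sequence which ends at $\frac14-\delta$. The result is
\[
\EE\big[\chi\Lambda(\tfrac14-\delta)\big]\leq Ck^{-15\theta}.
\]
If \eqref{eq:good} holds and $\lambda_1(\widetilde X)<\frac14-\delta$, then $\chi\Lambda(\frac14-\delta)\geq k^{-5\theta}$ for one of the two Laplacians. By Markov's inequality this has probability at most $Ck^{-10\theta}$. Proposition~\ref{prop:typ} completes the proof.
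\end{proof}

\subsection{Arbitrary values of the regularisation parameter}\label{sec:alleps}

For $\epsilon>\epsilon_0$ we have $\cM_g^{-,\epsilon}\subset\cM_g^{-,\epsilon_0}$. The general case of Theorem~\ref{thm:main} is therefore a consequence of the next statement.

\begin{proposition}
For every $\epsilon>\epsilon_0$ there is $c>0$ such that $\PP_g^{\epsilon_0}(\sys^-\geq\epsilon)\geq c$ for all large $g$.
\end{proposition}

\begin{proof}
Let $\rho$ be smooth, with $0\leq\rho\leq1$, equal to $1$ on $[0,\epsilon]$ and to $0$ beyond $2\epsilon$. Consider the vector field
\[
Y=\sum_\alpha\rho(\ell_\alpha)\nabla\ell_\alpha ,
\]
where $\alpha$ runs over simple one-sided geodesics.

Suppose that $\tau>16(\epsilon+1)$. By Lemma~\ref{lem:cyclic}, distinct lifts to $\HH$ of the contributing geodesics are more than $1$ apart. The gradient $\nabla\ell_\alpha$ is a Poincar\'e series over the lifts of $\alpha$, whose terms are $O(e^{-2\,\mathrm{dist}})$. Hence $\|Y\|_\infty$ and each contributing $\|\nabla\ell_\alpha\|_\infty$ are at most an absolute constant. Riera's formula \cite{Rie05}, applied on $\widetilde X$, gives $\|\nabla\ell_\alpha\|^2\geq c\ell_\alpha$, and $\langle\nabla\ell_\alpha,\nabla\ell_{\alpha'}\rangle\geq0$ for disjoint geodesics. Thus $Y\log\ell_\alpha\geq c$ whenever $\ell_\alpha\leq\epsilon$.

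Set $t_0=c^{-1}\log(\epsilon/\epsilon_0)$, and start the flow of $Y$ at a point of $\cM_g^{-,\epsilon_0}$ with $\tau\geq\frac1{10}\log k$. By (W3), all lengths change by at most a fixed factor $C_1$ up to time $t_0$. So, for large $g$, the estimates above persist. The flow stays in $\cM_g^{-,\epsilon_0}$ and ends in $\cM_g^{-,\epsilon}$.

By \eqref{eq:short} and Proposition~\ref{prop:typ}, there is a set $\Omega$ of such starting points, of probability at least $\frac12$, on which $1/\sys$ and $N_{2\epsilon C_1}$ are bounded by constants. Along the flow from $\Omega$, both $\sup\xi$ and the number of contributing geodesics stay bounded. Length functions are convex for the Weil--Petersson metric \cite{Wol87}, so
\[
\operatorname{div}_\nu Y\geq\sum_\alpha\Big(\rho(\ell_\alpha)\,d\ell_\alpha(\nabla\varphi)+\rho'(\ell_\alpha)\,d\ell_\alpha(\nabla\ell_\alpha)\Big)\geq-C
\]
by (W3) and Proposition~\ref{prop:torsion}. The image of $\Omega$ at time $t_0$ thus has measure at least $e^{-Ct_0}\nu(\Omega)$.
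\end{proof}

\appendix

\section{Adding a boundary}\label{app}

We prove Proposition~\ref{prop:dil} by comparing a cusp with a cone point of angle $2\pi$. The first step is a version of the dilaton equation of Do and Norbury \cite{DN09}. By Proposition~\ref{prop:rec} and induction, $V_{k+1,n+1}$ is analytic in its last variable on the strip $|\operatorname{Im}L|<2\pi$, with polynomial growth in the other variables. We call the last boundary \emph{marked}. In this appendix, $\vartheta\in[\pi,2\pi)$.

\begin{lemma}\label{lem:dilaton}
For $k,n\geq1$ and $\mathbf L\in[0,\infty)^n$,
\[
-\partial_\vartheta V_{k+1,n+1}(\mathbf L,i\vartheta)\longrightarrow4\pi k\,V_{k,n}(\mathbf L)\qquad\text{as }\vartheta\to2\pi .
\]
The left-hand side is bounded by a polynomial in $\mathbf L$, uniformly in $\vartheta$.
\end{lemma}

\begin{proof}
Use induction on $k$, and apply the recursion at the first boundary, of length $L$. We have
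\[
-\partial_\vartheta R(L,i\vartheta,x)=P_\vartheta(x-L)-P_\vartheta(x+L),\qquad P_\vartheta(t)=\frac{\sin\frac\vartheta2}{2(\cos\frac\vartheta2+\cosh\frac t2)} .
\]
The function $P_\vartheta$ has integral $\vartheta$ and uniform exponential tails, and it concentrates at $0$. The term which merges the first and the marked boundaries contributes
\[
\frac2L\int_{\mathbb R}P_\vartheta(t)\,(L+t)\,V_{k,n}(|L+t|,B)\,dt\longrightarrow4\pi V_{k,n}(L,B).
\]
Since $xV_{k,n}(|x|,B)$ is odd and $C^1$ in $x$, with polynomially bounded derivative, this limit and the polynomial bound also hold at $L=0$.

In every other term, the marked boundary lies in a smaller component. If that component has complexity one, its derivative is $0$ or $2P_\vartheta(x)$ by \eqref{eq:base}. Such terms vanish in the limit, because $xP_\vartheta(x)$ is bounded and tends to zero pointwise. By induction and dominated convergence, the remaining terms reproduce the recursion for $V_{k,n}$. Each is multiplied by $4\pi$ times the total complexity $k-1$ of its components.
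\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dil}]
All constants in this proof are independent of $\epsilon\leq\frac15$. Apply the recursion at the marked boundary, of length $L$, with all other lengths zero. Write $V(x)=V_{k,n+1}(x,0)$ and $\mathsf w(x)=|x|V(|x|)$.

Each positive term is a superposition of the functions $D(L,v)$ with $v\geq0$, because $R(L,0,x)=D(L,x)$ and $\mathsf c=xD+\int_x^\infty D$. The negative part of $K$ contributes $-\int_0^\infty H(L,u)\Xi(u)\,du$, where
\[
\Xi(u)=\frac12\int_0^{2\epsilon}\sm(da)\int_{u-a}^{u+a}\mathsf w(x)\,dx .
\]
After integrating by parts, we obtain a positive measure $\sigma$ on $(0,\infty)$ such that
\begin{equation}\label{eq:marked}
V_{k+1,n+1}(0,L)=\int\frac{D(L,v)}L\,\sigma(dv)-\Xi(0)-\int_0^\infty\frac{D(L,v)}L\,\Xi'(v)\,dv .
\end{equation}

At $L=i\vartheta$ we have
\[
\partial_LD=1-\frac{\sinh\frac v2}{\cosh\frac v2+\cos\frac\vartheta2},
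\]
which decreases in the angle on $[0,2\pi)$, and $D/L$ is its average over $[0,\vartheta]$. It follows that
\[
0\leq-\partial_\vartheta\frac DL\leq\frac2{e^{v/2}-1},\qquad\lim_{\vartheta\to2\pi}\Big(-\partial_\vartheta\frac DL\Big)=\frac1{\pi(e^{v/2}-1)}\geq\frac1{2\pi}\,\frac DL\Big|_{L=0}.
\]
At $L=0$, the first term of \eqref{eq:marked} is at least $V_{k+1,n+1}(0)$. Lemma~\ref{lem:dilaton} and Fatou's lemma therefore give
\[
4\pi k\,V_{k,n}(0)\geq\frac1{2\pi}V_{k+1,n+1}(0)-2\int_0^\infty\frac{|\Xi'(v)|}{e^{v/2}-1}\,dv .
\]
By Lemma~\ref{lem:ker}(b), $|\mathsf w(v+a)-\mathsf w(v-a)|\leq C\min(a,v)(1+v)V(v)$ for $a\leq1$. Since $\sm(da)\leq C\,da/a$ there, the last integral is at most
\[
C\epsilon\log(1/\epsilon)\int_0^\infty ve^{-v/2}V(v)\,dv\leq C\epsilon\log(1/\epsilon)\,V_{k+1,n+1}(0).
\]
The final inequality uses $K\geq H$ in the crosscap term of the recursion. For small $\epsilon$ this error is absorbed, which proves the proposition.
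\end{proof}

\end{document}
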